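\documentclass[a4paper,10pt]{amsart}
\usepackage{amssymb}

\newtheorem{proposition}{Proposition}[section]
\newtheorem{theorem}[proposition]{Theorem}
\newtheorem{lemma}[proposition]{Lemma}
\newtheorem{corollary}[proposition]{Corollary}
\newtheorem{remark}[proposition]{Remark}

\newcommand{\lct}{\mathrm{lct}}
\newcommand{\ord}{\mathrm{ord}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fb}{\mathfrak{b}}
\newcommand{\fc}{\mathfrak{c}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fn}{\mathfrak{n}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\fr}{\mathfrak{r}}

\begin{document}
\title[$\fm$-adic constancy of log canonical thresholds]{The $\fm$-adic constancy of log canonical thresholds in positive characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\fa$ be an ideal of $k[[x_1,\dots,x_n]]$, where $k$ is algebraically closed. In characteristic zero, Koll\'ar and de Fernex, Ein and Musta\c t\u a showed that a log canonical threshold computed at the closed point depends only on a finite jet of $\fa$. We prove this in every positive characteristic and every dimension, without resolution of singularities. We also prove that thresholds of ideals of power series form a closed set, whose decreasing limits are thresholds in smaller dimension. Over a finite field, we obtain the ascending chain condition in dimension four.
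\end{abstract}

\maketitle

\section{Introduction}

Let $k$ be an algebraically closed field of characteristic $p>0$. Let $R=k[[x_1,\dots,x_n]]$ and let $\fm$ be its maximal ideal.

A \textit{prime divisor} $E$ over an excellent regular local ring $S$ is a discrete valuation ring of the fraction field of $S$ which contains $S$ and is essentially of finite type over it. Its \textit{log discrepancy} $A(E)$ is one plus its coefficient in the relative canonical divisor. By a \textit{divisorial valuation of} $S$ we mean a valuation $v=e\cdot\ord_E$, where $e\geq1$ is an integer and $E$ is centered at the closed point. We put $A(v)=eA(E)$. The \textit{log canonical threshold} of a proper ideal $\fa\subset S$ is
$$\lct(\fa)=\inf_v\frac{A(v)}{v(\fa)},$$
with $\lct(0)=0$. For $S=R$, allowing other centers does not change this number (Corollary \ref{centers}). We never assume that the infimum is attained.

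One has $\lct(\fa+\fm^N)\to\lct(\fa)$ as $N\to\infty$. The convergence need not be stationary, as $\fa=(x_1)$ shows for $n\geq2$. But in that example the threshold comes from a non-closed point. This leads to the problem of \textit{$\fm$-adic constancy}:

\medskip
\textit{Is a threshold which is computed at the closed point determined by a finite jet of the ideal?}
\medskip

In characteristic zero the answer is positive. Koll\'ar \cite{K} obtained it from the minimal model program. De Fernex, Ein and Musta\c t\u a \cite[Theorem 1.4]{dFEM} obtained it from the Koll\'ar--Shokurov connectedness theorem, and it is the main step in their proof of Shokurov's ascending chain condition (ACC) on smooth varieties. Both arguments rest on resolution of singularities and on vanishing theorems. In characteristic $p$, the closest results we know are the following:

$\bullet$ Zhu \cite{Z} extended the description of thresholds by arcs due to Musta\c t\u a \cite{M} and Ein, Lazarsfeld and Musta\c t\u a \cite{ELM};

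$\bullet$ Canton \cite{C} defined log discrepancies on spaces of real valuations and studied the valuations which compute thresholds;

$\bullet$ Lee \cite{L} studied thresholds of plane curves, and Birkar \cite{B} proved the ACC for threefolds when $p>5$;

$\bullet$ for a different invariant, the $F$-pure threshold, $\fm$-adic constancy was studied by Hern\'andez, N\'u\~nez-Betancourt and Witt \cite{HNW} and the ACC was proved by Sato \cite{S}.

\medskip
We solve the problem for all $n$ and $p$ (Theorem \ref{main}):

\medskip
\textit{If $\lct(\fa+\fm^N)=\lct(\fa)$, then all ideals which agree with $\fa$ modulo $\fm^{N+1}$ have the same threshold. If $\fa\neq0$ and there is no such $N$, then $\lct(\fa)=\lct(\fa R_\fp)$ for a prime $\fp\neq\fm$.}
\medskip

The statement of \cite{dFEM} in terms of a divisor holds as well (Corollary \ref{divisor}). Next, we get characteristic $p$ versions, for power series, of the theorems of de Fernex and Musta\c t\u a \cite{dFM} and Koll\'ar \cite{K} on limits of thresholds (Corollary \ref{closed}). Finally, we prove the ACC for ideals of $\mathbf F_q[[x_1,\dots,x_4]]$, for every fixed $q$ (Corollary \ref{acc}). We do not obtain the ACC for $n\geq5$, nor over infinite fields.

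The connectedness theorem is replaced by Proposition \ref{sum}, which adds two valuations by making two families of arcs collide.

\section{Construction of a valuation bounding a sum}

A divisorial valuation is reached by finitely many blow-ups with centers over the closed point, and these commute with completion. So we may identify the divisorial valuations of $R$ and of $k[x]_{(x)}$, together with their log discrepancies.

A \textit{closed cylinder} in the space of arcs $k[[t]]^n$ is the preimage of a closed subset of some $(k[t]/t^m)^n$. Its codimension and irreducibility are those of that subset. We use the following theorem of Zhu \cite[Theorem A]{Z}:

\medskip
\textit{If $C$ is an irreducible closed cylinder of arcs through $0$, then $\ord_C(h)=\min_{\gamma\in C}\ord_th(\gamma)$ is a divisorial valuation. For each divisorial valuation $v$ there is a unique maximal irreducible closed cylinder $C_v$ with $\ord_{C_v}=v$, and its codimension is $A(v)$.}
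\medskip

In particular $A(\ord_C)\leq\mathrm{codim}\,C$ and $A(v)\geq nv(\fm)$. For an ideal generated by polynomials, it follows that
\begin{equation}\label{jets}
\lct(\fa)=\inf_{m\geq1}\frac1m\,\mathrm{codim}\{\gamma\:|\:\gamma(0)=0,\ \ord_t\,\fa(\gamma)\geq m\}.
\end{equation}

\begin{proposition}\label{sum}
Let $v,w$ be divisorial valuations of $R$. There is a divisorial valuation $u$ of $R$ such that
$$A(u)\leq A(v)+A(w)\quad\mbox{and}\quad u(h)\geq v(h)+w(h)\ \mbox{ for all }h\in R.$$
\end{proposition}

\textit{Proof:} The cylinders $C_v$ and $C_w$ are closed and stable under the substitutions $t\mapsto\lambda t$, $\lambda\in k^*$. Hence both contain the constant arc $0$. Choose $m$ such that they are the preimages of subvarieties $V,W$ of $(k[t]/t^m)^n$.

Let $P$ be the space of $n$-tuples of polynomials in $t$ of degree $<2m$. Put
$$Z^\circ=\{(\rho,s)\in P\times k^*\:|\:\rho(t)\in C_v,\ \rho(t+s)\in C_w\}.$$
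By the Chinese remainder theorem, $Z^\circ\simeq V\times W\times k^*$. Its closure $Z$ in $P\times k$ is therefore irreducible, of codimension $A(v)+A(w)$. It contains $(0,s)$ for all $s$. So its fibre $Z_0$ over $s=0$ is non-empty, and by Krull's theorem it has pure codimension $A(v)+A(w)$ in $P$.

Identify $P$ with $(k[t]/t^{2m})^n$ and let $C$ be the cylinder over a component of $Z_0$. Fix $0\neq h\in k[x]$ and $\eta\in k[t]^n$. The condition
$$t^{v(h)}(t-s)^{w(h)}\ \mbox{ divides }\ h\big(\rho+t^m(t-s)^m\eta\big)$$
is closed in $(\rho,s)$, because the polynomial on the left is monic. It holds on $Z^\circ$, hence on $Z$. Taking $s=0$, we get $\ord_th(\gamma)\geq v(h)+w(h)$ for all polynomial arcs $\gamma\in C$, and then for all $\gamma\in C$ by truncation.

In particular the arcs of $C$ pass through $0$. The valuation $u=\ord_C$ has the required properties on $k[x]$, and therefore on $R$ by continuity. \hfill$\Box$

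\begin{remark}
\textbf{a)} Letting points of the source collide is the device behind the factorization structure of arc spaces (see Kapranov and Vasserot \cite{KV}). Passing a lower bound on the order of a function to the closure of a family of arcs is the argument of the valuative criterion in the Nash problem (see Pl\'enat and Popescu-Pampu \cite[Proposition 2.1]{PP}).

\textbf{b)} In characteristic zero, a related convexity of log discrepancies was proved with multiplier ideals by Xu and Zhuang \cite{XZ}.
\end{remark}

The proposition gives at once the classical estimate
\begin{equation}\label{approx}
\lct(\fa)\leq\lct(\fa+\fm^N)\leq\lct(\fa)+\frac nN.
\end{equation}
Indeed, for $\fa\neq0$, apply it to $Nv$ and $v(\fa)\ord_\fm$. This yields $u$ with $u(\fa+\fm^N)\geq Nv(\fa)$ and $A(u)\leq NA(v)+nv(\fa)$. For $\fa=0$, use $\ord_\fm$.

\section{A criterion for preserving log canonicity}

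Fix real numbers $c,\sigma\geq0$. For a non-zero proper ideal $\fa$ of $R$, put
$$\delta_\fa(v)=A(v)-c\,v(\fa)-\sigma\,v(\fm).$$

\begin{proposition}\label{criterion}
Suppose that $\delta_\fa\geq0$ on all divisorial valuations of $R$. Let $\fn$ be a non-zero ideal. Suppose that there are divisorial valuations $(v_i)_{i\geq1}$ such that
$$d_i:=v_i(\fn)-v_i(\fa)>0\quad\mbox{and}\quad\delta_\fa(v_i)/d_i\to0.$$
Then $\delta_\fb\geq0$ for every ideal $\fb$ with $\fb+\fn=\fa+\fn$.
\end{proposition}

\textit{Proof:} As $v_i(\fn)>v_i(\fa)$, we have $v_i(\fb)=v_i(\fa)$. In particular $\fb$ is non-zero and proper. Let $w$ be a divisorial valuation and put $l=w(\fb)$. Let $u$ be given by Proposition \ref{sum} for $lv_i$ and $d_iw$. Then
$$u(\fb)\geq lv_i(\fa)+d_il,\qquad u(\fn)\geq lv_i(\fn)=lv_i(\fa)+d_il.$$
Since $\fa\subset\fb+\fn$, we get $u(\fa)\geq lv_i(\fa)+d_iw(\fb)$. Therefore
$$0\leq\delta_\fa(u)\leq l\,\delta_\fa(v_i)+d_i\,\delta_\fb(w).$$
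Dividing by $d_i$ and letting $i\to\infty$ gives $\delta_\fb(w)\geq0$. \hfill$\Box$

\section{Polydiscs and limits of valuations}

In order to take limits, we replace a divisorial valuation by an object of bounded degree, at the cost of a small error.

All differentials are taken over $\mathbf F_p$. The regular local rings $T$ which appear below are $F$-finite. So $\Omega_T$ is free, and the differentials of a regular system of parameters are part of a basis. Writing $dx=dx_1\wedge\dots\wedge dx_n$, we have $A(E)=1+\ord_E(dx)$.

Let $S$ be a localization of $k[x]$ or of $k[[x]]$ at a prime, and let $\partial^{[\beta]}$ be its Hasse derivatives. Let $\fa$ be a non-zero ideal of $S$ and let $a,D$ be positive integers. A \textit{polydisc of type $(a,D)$ for} $\fa$ consists of:

$\bullet$ a local homomorphism $\xi:S\to O$ to a valuation ring;

$\bullet$ a non-zero element $\theta$ of the maximal ideal of $O$;

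$\bullet$ an $n$-tuple $\psi$ of elements of $\theta O[U_1,\dots,U_n]$, of degree $\leq D$, with $\psi(0)=0$.

\noindent We require that $\det\psi'(0)$ divide $\theta^a$, and that the ring homomorphism
$$S\to O[[U]],\qquad h\mapsto h^\psi=\sum_\beta\xi(\partial^{[\beta]}h)\,\psi^\beta,$$
send $\fa$ into $\theta^DO[[U]]$. The last condition need only be checked on generators of $\fa$, and only the terms with $|\beta|<D$ matter. Thus a polydisc is described by \textit{finitely many divisibility relations} in $O$.

\begin{lemma}\label{todisc}
Let $\fa\subset R$ be non-zero and proper, let $v$ be a divisorial valuation and put $O=\bigcup_jk[[t^{1/j}]]$. There is a local $k$-homomorphism $\xi:R\to O$ with $\ord_t\xi(\fm)=v(\fm)/v(\fa)$ and the following property. Whenever $a\geq DA(v)/v(\fa)+n$, there is a polydisc $(\xi,t^{1/D},\psi)$ of type $(a,D)$ for $\fa$.
\end{lemma}

\textit{Proof:} We may assume that $v=\ord_E$. Take formal coordinates $y$ at a general closed point of $E$ on a birational model of $\mathbf A^n$, with $E=\{y_1=0\}$. Write $x=\pi(y)$. Then $\fm$ generates $(y_1^{v(\fm)})$, the ideal $\fa$ maps into $(y_1^{v(\fa)})$, and $\det\pi'$ is a unit times $y_1^{A(v)-1}$.

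Put $\tau=t^{1/v(\fa)}$, $\theta=t^{1/D}$, $y^0=(\tau,0,\dots,0)$ and $\xi(h)=h(\pi(y^0))$. Consider
$$\Psi(U)=\pi(\tau+\tau\theta U_1,\theta U_2,\dots,\theta U_n)-\pi(y^0).$$
For $h\in\fa$, Taylor's formula shows that $h^\Psi=h(\pi(y^0)+\Psi)$ is divisible by $\tau^{v(\fa)}=\theta^D$. The part of degree $j$ of $\Psi$ is divisible by $\theta^j$. So its truncation $\psi$ in degree $D$ satisfies $h^\psi\equiv h^\Psi$ modulo $\theta^D$. Finally, $\det\psi'(0)$ is a unit times $\tau^{A(v)}\theta^n$, which divides $\theta^a$. \hfill$\Box$

\begin{lemma}\label{fromdisc}
If $\fa\subset S$ has a polydisc of type $(a,D)$, then $\lct(\fa)\leq a/D$.
\end{lemma}

\textit{Proof:} The finitely many elements of $O$ which occur in the divisibility relations generate a Noetherian algebra over $\xi(S)$. Its localization at the center of $O$ is not a field, so it is dominated by a discrete valuation ring. Hence we may assume that $O$ is a discrete valuation ring, with uniformizer $\varpi$.

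Let $W$ be the discrete valuation ring $O[[U]]_{(\varpi)}$ and let $\phi:S\to W$ be given by $\phi(h)=h^\psi$. It is local, as $h^\psi\equiv\xi(h)$ modulo $\theta$. The determinant $J=\det(\partial\phi(x_i)/\partial U_j)$ has constant term $\det\psi'(0)$. Therefore
\begin{equation}\label{orders}
\ord_WJ\leq a\,\ord_W\theta,\qquad\ord_W\phi(\fa)\geq D\,\ord_W\theta.
\end{equation}

Let $\fr=\ker\phi$. As $J\neq0$, the $dx_i$ remain independent in $\Omega_{\kappa(\fr)}$. The exact sequence
$$0\to\fr S_\fr/\fr^2S_\fr\to\Omega_S\otimes\kappa(\fr)\to\Omega_{\kappa(\fr)}\to0$$
then gives $\fr=0$. So $w=\ord_W\circ\phi$ is a valuation centered at the closed point of $S$.

Let $S=S_0\subset S_1\subset\cdots$ be the successive quadratic transforms along $w$. Write $dx=J_j\omega_j$, where $\omega_j$ generates $\wedge^n\Omega_{S_j}$. Taking Jacobian determinants with respect to $U$ defines a map $\phi^*:\wedge^n\Omega_{S_j}\to W$, and $J=\phi(J_j)\,\phi^*\omega_j$. If $\dim S_j\geq2$, then $J_{j+1}/J_j$ generates $\fm_{S_j}^{\dim S_j-1}S_{j+1}$, so $w(J_{j+1})>w(J_j)$. But $w(J_j)\leq\ord_WJ$ for all $j$. Hence some $S_j$ is a prime divisor $E$, and $w=e\cdot\ord_E$.

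Let $y$ be a uniformizer of this $S_j$. Then $dy$ is part of a basis of $\Omega_{S_j}$. The element $\phi(y)$ lies in $\varpi^eW$, and so do its derivatives with respect to $U$. Thus $\ord_W\phi^*\omega_j\geq e$, which gives $\ord_WJ\geq w(J_j)+e=A(w)$. We conclude by (\ref{orders}). \hfill$\Box$

\medskip
From now on, fix a non-principal ultrafilter on the positive integers. The words \textit{almost all} refer to it.

\begin{proposition}\label{escape}
Let $\fa\subset R$ be non-zero and proper. Let $v_i$ be divisorial valuations such that $A(v_i)/v_i(\fa)\to c$ and $v_i(\fa)/v_i(\fm)\to\infty$. Then there is a prime $\fp\neq\fm$ containing $\fa$ such that $\lct(\fa R_\fp)\leq c$.
\end{proposition}

\textit{Proof:} Let $\xi_i:R\to O$ be given by Lemma \ref{todisc}. Let $O^*$ be the ultrapower of $O$, which is a valuation ring, and let $O'$ be its localization at the prime $\sqrt{tO^*}$. The $\xi_i$ define a homomorphism $\xi:R\to O'$. Let $\fp$ be the preimage of the maximal ideal. It contains $\fa$, and it differs from $\fm$ because $\ord_t\xi_i(\fm)\to0$.

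Fix $D$ and put $a=\lfloor Dc\rfloor+n+1$. For large $i$ we have polydiscs $(\xi_i,t^{1/D},\psi_i)$ of type $(a,D)$. As their degrees are bounded, the $\psi_i$ define a tuple $\psi$ of polynomials over $O'$, which satisfies the same divisibility relations. This is a polydisc of type $(a,D)$ for $\fa R_\fp$. By Lemma \ref{fromdisc}, $\lct(\fa R_\fp)\leq c+(n+1)/D$. The prime $\fp$ does not depend on $D$, so we may let $D\to\infty$. \hfill$\Box$

\medskip
The limit ideal in the next proof is the one introduced by de Fernex and Musta\c t\u a \cite{dFM}.

\begin{proposition}\label{limit}
Let $k_i$ be algebraically closed fields of characteristic $p$, and let $\fa_i\subset k_i[[x]]$ be proper ideals with $\lct(\fa_i)\to c$. There are an algebraically closed field $K$ of characteristic $p$ and a proper ideal $\fa\subset K[[x]]$ such that $\lct(\fa)=c$. Moreover, for each $N$, one has $\lct(\fa_i)\leq\lct(\fa+\fm^N)$ for almost all $i$.
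\end{proposition}

\textit{Proof:} Let $K$ be the ultraproduct of the $k_i$. For given $N$, choose $\binom{N+n}{n}$ polynomials $f_{ij}$ which span the space of polynomials of degree $\leq N$ in $\fa_i+\fm^N$. Their ultraproducts $f_j\in K[x]$ generate an ideal $\fc_N\supset\fm^N$ of $K[[x]]$. We have $\fc_{N+1}+\fm^N=\fc_N$. By completeness, $\fa=\bigcap_N\fc_N$ satisfies $\fa+\fm^N=\fc_N$.

The ideal of relations over $\mathbf F_p$ among the coefficients of the $f_j$ is finitely generated. So, for almost all $i$, the coefficients of the $f_{ij}$ are a specialization of those of the $f_j$. The loci in (\ref{jets}) are cones for the action $t\mapsto\lambda t$, so their codimension may be computed at the arc $0$. By Chevalley's semicontinuity theorem, it cannot increase under specialization. Hence
$$\lct(\fa_i)\leq\lct(\fa_i+\fm^N)\leq\lct(\fc_N)$$
for almost all $i$. In particular $c\leq\lct(\fc_N)$.

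Conversely, by (\ref{approx}) there are divisorial valuations $v_i$ with
$$\limsup_i\frac{A(v_i)}{v_i(\fa_i+\fm^N)}\leq c+\frac nN.$$
Apply Lemma \ref{todisc} to $v_i$ and $\fa_i+\fm^N$, and form $O'$ from the ultraproduct of the rings $\bigcup_jk_i[[t^{1/j}]]$ as in the previous proof. Now $\ord_t\xi_i(\fm)\geq1/N$, so we obtain a local homomorphism $K[x]_{(x)}\to O'$. As before, for every $D$ we get a polydisc of type $(\lfloor D(c+n/N)\rfloor+n+1,D)$ for the ideal generated by the $f_j$. Lemma \ref{fromdisc} gives $\lct(\fc_N)\leq c+n/N$. By (\ref{approx}), $\lct(\fa)=\lim_N\lct(\fc_N)=c$. \hfill$\Box$

\section{Divisors with non-closed center}

Let $T\supset R$ be a regular local ring, essentially of finite type over $R$ and with the same fraction field. Let $y_1,\dots,y_r$ be a regular system of parameters, $\kappa$ the residue field and $\fp$ the center of $T$ on $R$. A bar denotes reduction to $\kappa$. We write $d\log y$ for $\bigwedge_jdy_j/y_j$, and similarly for other tuples.

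The following lemma uses the standard lifting construction for composite valuations (see Novacoski and Spivakovsky \cite{NS}).

\begin{lemma}\label{lift}
Let $V$ be a discrete valuation ring with fraction field $\kappa$, essentially of finite type over $R/\fp$. Let $G\subset T$ be a finite set and let $\eta\in\wedge^{n-r}\Omega_T$ have non-zero image $\bar\eta\in\wedge^{n-r}\Omega_\kappa$. For every large integer $M$ there is a prime divisor $F$ over $R$ such that:

(i) $\ord_Fy_j=M$ for all $j$;

(ii) for $g\in G$, $\ord_Fg=\ord_V\bar g$ if $\bar g\neq0$, and $\ord_Fg>0$ otherwise;

(iii) $\ord_F(d\log y\wedge\eta)=\ord_V\bar\eta$.
\end{lemma}

\textit{Proof:} Write $V$ as a localization of a finitely generated $R/\fp$-algebra $\bar B$, and $T$ as a localization of $R[g_1,\dots,g_s]$. Lift generators of $\bar B$ to $T$. In the $R$-algebra which they generate, choose $b_j$ with $\bar b_j\neq0$ and $\bar b_j\bar g_j\in\bar B$. Adjoin the $b_jg_j$ and the $y_j$, and localize at the preimage of $\fm_V$. We get a local ring $B\subset T$ such that $\fr=B\cap\fm_T$ satisfies $B/\fr=V$ and $B_\fr=T$.

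Choose $b\in B\setminus\fr$ with $b\fr\subset(y)B$, and put $y'_j=y_j/b$. Then $B[y']\cap\fm_T=(y')$, with quotient $V$. Let $z\in B$ lift a uniformizer of $V$ and let $S$ be the localization of $B[y']$ at $(y',z)$. As $S_{(y')}=T$, we have $\dim S\geq r+1$. So $S$ is regular, with parameters $y',z$.

Put $M'=M-\ord_V\bar b$ and let $F$ be the prime divisor $S[y'/z^{M'}]_{(z)}$. It gives order $1$ to $z$ and order $M'$ to each $y'_j$. An element of $S$ whose residue has order $e$ is congruent modulo $(y')$ to a unit times $z^e$. Every element of $T$ is a quotient of elements of $S$ whose denominator has non-zero residue. This proves (i) and (ii) for large $M$.

Complete $dy',dz$ to a basis of $\Omega_S$ by differentials $dw_1,\dots,dw_{n-r-1}$. The form $\omega=d\log y'\wedge d\log z\wedge dw$ has order $-1$ along $F$. We have $d\log y\wedge\eta=g\omega$, where $g\in T$ and $\bar\eta=\bar g\,d\log\bar z\wedge d\bar w$. So (iii) follows from (ii), once $g$ is added to $G$. \hfill$\Box$

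\begin{corollary}\label{centers}
Let $\fa\subset R$ be non-zero and proper. Then $A(E)\geq\lct(\fa)\,\ord_E(\fa)$ for every prime divisor $E$ over $R$. Hence $\lct(\fa R_\fp)\geq\lct(\fa)$ for all primes $\fp\supset\fa$.
\end{corollary}

\textit{Proof:} We may assume that the center $\fp$ of $E$ is not $\fm$. Let $T$ be the valuation ring of $E$. Choose $V$ dominating $R/\fp$, by taking the normalized blow-up of $\fm$ on a projective model of $\kappa$ over $R/\fp$. Lemma \ref{lift} gives divisors $F$ centered at $\fm$ with
$$A(F)=MA(E)+O(1),\qquad\ord_F(\fa)=M\,\ord_E(\fa)+O(1).$$
Let $M\to\infty$. \hfill$\Box$

\medskip
The next proposition is the only place where we resolve singularities. Cossart and Piltant \cite[Theorem 1.1]{CP} proved that a reduced separated excellent scheme of dimension $\leq3$ has a proper birational regular model. Cossart, Jannsen and Saito \cite{CJS} proved that a nowhere dense closed subset of dimension $\leq2$ of a regular excellent scheme becomes a simple normal crossings divisor on a regular projective modification which is an isomorphism outside it. So, in dimension $\leq3$, finitely many ideals can be made invertible, and their divisors together with those of given rational functions and top forms can be given simple normal crossings support.

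\begin{proposition}\label{four}
Suppose that $n\leq4$. Let $\fa\subset R$ be non-zero and proper, put $c=\lct(\fa)$ and
$$\sigma=\inf_v\frac{A(v)-c\,v(\fa)}{v(\fm)}.$$
Then $\sigma$ is approached by a sequence of divisorial valuations along which $v(\fa)/v(\fm)$ is bounded.
\end{proposition}

\textit{Proof:} Take a minimizing sequence $v_i$. We may assume that $v_i(\fa)/v_i(\fm)\to\infty$. We show that $\sigma$ is then attained by a single divisor.

The rational functions $h$ with $v_i(h)\geq0$ for almost all $i$ form a valuation ring $\mathcal O$ dominating $R$. Those for which $v_i(h)/v_i(\fm)$ tends to $+\infty$ along the ultrafilter form a prime $P$ of $\mathcal O$. The prime $\fp=P\cap R$ contains $\fa$ and differs from $\fm$. Choose generators $f_1,\dots,f_s$ of $\fa$, and number them and the variables so that $\fa\mathcal O=f_1\mathcal O$ and $\fm\mathcal O=x_1\mathcal O$.

As $\dim R_\fp\leq3$, there is a ring $T$ as above, dominated by $\mathcal O_P$, in which
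$$\fa T=f_1T,\qquad f_1=y^\alpha g,\qquad dx=y^\gamma\,d\log y\wedge\eta,$$
with $\bar g\neq0$ and $\bar\eta\neq0$. Here $r\geq1$. Put $\lambda_j=\gamma_j-c\alpha_j$. By Corollary \ref{centers}, $\lambda_j\geq0$.

By the dimension formula, a projective model of $\kappa$ over $R/\fp$ has dimension $n-r\leq3$. Resolve it and localize at the center of $\mathcal O/P$. We get a regular local ring $\bar S$ with fraction field $\kappa$ and parameters $\bar z_1,\dots,\bar z_d$, which contains the residues of all $f_j/f_1$ and $x_j/x_1$, and in which, up to units,
$$\bar g=\bar z^\beta,\qquad\bar x_1=\bar z^m,\qquad\bar\eta=\bar z^\varepsilon\,d\log\bar z\wedge d\log\bar w.$$
Here $\bar w$ is a tuple of units whose differentials complete the $d\bar z_l$ to a basis. Put $\mu_l=\varepsilon_l-c\beta_l$, and lift $\bar z,\bar w$ to tuples $z,w$ in $T$.

An element of $T$ whose residue is a unit of $\bar S$ is a unit of $\mathcal O$. So, up to units of $\mathcal O$,
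$$f_1=y^\alpha z^\beta,\qquad x_1=z^m,\qquad dx=y^\gamma z^\varepsilon\,d\log y\wedge d\log z\wedge d\log w.$$
A product of logarithmic differentials has at most a simple pole along any prime divisor. Hence, for almost all $i$,
$$A(v_i)-c\,v_i(\fa)\geq\sum_j\lambda_jv_i(y_j)+\sum_l\mu_lv_i(z_l),\qquad v_i(\fm)=\sum_lm_lv_i(z_l).$$
Divide by $v_i(\fm)$ and take the limit along the ultrafilter. We have $y_j\in P$, while $z_l\in\mathcal O\setminus P$, so that $v_i(z_l)/v_i(\fm)$ has a finite limit $\zeta_l\geq0$. It follows that all $\lambda_j$ vanish, and that
\begin{equation}\label{convex}
\sigma\geq\sum_l\mu_l\zeta_l,\qquad1=\sum_lm_l\zeta_l.
\end{equation}

Apply Lemma \ref{lift} to $V=\bar S_{(\bar z_l)}$, with $G$ containing $g$, $x_1$ and the ratios $f_j/f_1$, $x_j/x_1$. We get a prime divisor $F_l$ with
$$A(F_l)=M\sum_j\gamma_j+\varepsilon_l,\qquad\ord_{F_l}(\fa)=M\sum_j\alpha_j+\beta_l,\qquad\ord_{F_l}(\fm)=m_l.$$
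As the $\lambda_j$ vanish, $A(F_l)-c\,\ord_{F_l}(\fa)=\mu_l$. Thus $\mu_l\geq\sigma m_l$: this is the definition of $\sigma$ if $m_l>0$, and Corollary \ref{centers} if $m_l=0$. By (\ref{convex}), there is $l$ with $m_l\zeta_l>0$, and for this $l$ we must have $\mu_l=\sigma m_l$. So $F_l$ attains $\sigma$. \hfill$\Box$

\section{The proof of the main theorem}

\begin{theorem}\label{main}
Let $\fa$ be a non-zero proper ideal of $R=k[[x_1,\dots,x_n]]$.

(i) If $\lct(\fa+\fm^N)=\lct(\fa)$, then $\lct(\fb)=\lct(\fa)$ for every ideal $\fb$ such that $\fb+\fm^{N+1}=\fa+\fm^{N+1}$.

(ii) If $\lct(\fa+\fm^N)>\lct(\fa)$ for all $N$, then $\lct(\fa)=\lct(\fa R_\fp)$ for some prime $\fp\neq\fm$ containing $\fa$.
\end{theorem}

\textit{Proof:} Put $c=\lct(\fa)$.

(i) We have $c\geq\lct(\fm^N)>0$. Choose divisorial valuations $v_i$ with $A(v_i)/e_i\to c$, where $e_i=v_i(\fa+\fm^N)$. From $ce_i\leq c\,v_i(\fa)\leq A(v_i)$ we deduce
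$$\frac{v_i(\fa)}{e_i}\to1,\qquad\frac{A(v_i)-c\,v_i(\fa)}{e_i}\to0.$$
On the other hand, $v_i(\fm^{N+1})\geq(1+1/N)e_i$. So $v_i(\fm^{N+1})-v_i(\fa)\geq e_i/(2N)$ for large $i$. Proposition \ref{criterion}, with $\sigma=0$ and $\fn=\fm^{N+1}$, gives $\lct(\fb)\geq c$. The opposite inequality holds because $\fb\subset\fa+\fm^N$.

(ii) Choose $v_i$ with $A(v_i)/v_i(\fa)\to c$. If we had $v_i(\fa)\leq Nv_i(\fm)$ along a subsequence, then $\lct(\fa+\fm^N)$ would equal $c$. Hence $v_i(\fa)/v_i(\fm)\to\infty$. We conclude by Proposition \ref{escape} and Corollary \ref{centers}. \hfill$\Box$

\begin{remark}
\textbf{a)} The hypothesis of (i), for some $N$, is clearly necessary for $\fm$-adic constancy. By (ii), it holds whenever $\lct(\fa)<\lct(\fa R_\fp)$ for all non-maximal primes $\fp\supset\fa$.

\textbf{b)} The exponent $N+1$ cannot be replaced by $N$: take $\fa=\fm^N$ and $\fb=\fm^{N+1}$.
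\end{remark}

\begin{corollary}\label{divisor}
Let $\fa\subset R$ be non-zero and proper, and suppose that a prime divisor $E$ centered at $\fm$ computes $\lct(\fa)$. Put $\fn=\{h\in R\:|\:\ord_Eh>\ord_E\fa\}$. If $\fb+\fn=\fa+\fn$, then $\lct(\fb)=\lct(\fa)$.
\end{corollary}

\textit{Proof:} Proposition \ref{criterion}, with $c=\lct(\fa)$, $\sigma=0$ and $v_i=\ord_E$, gives $\lct(\fb)\geq\lct(\fa)$. Equality follows from $\ord_E\fb=\ord_E\fa$. \hfill$\Box$

\medskip
Let $\mathcal T_n$ be the set of thresholds of proper ideals of $K[[x_1,\dots,x_n]]$, where $K$ runs through the algebraically closed fields of characteristic $p$.

\begin{corollary}\label{closed}
The set $\mathcal T_n$ is closed in $\mathbf R$. A non-zero limit of a strictly decreasing sequence in $\mathcal T_n$ is the threshold of an ideal in an excellent regular local ring of characteristic $p$ and dimension at most $n-1$.
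\end{corollary}

\textit{Proof:} The first assertion is Proposition \ref{limit}. If $\lct(\fa_i)>c>0$ for all $i$, the ideal $\fa$ given by that proposition is non-zero and satisfies $\lct(\fa+\fm^N)>c=\lct(\fa)$ for all $N$. Apply Theorem \ref{main} (ii). \hfill$\Box$

\medskip
The residue field of this last ring may be imperfect. Unlike in characteristic zero, we do not claim that the limit lies in $\mathcal T_{n-1}$.

In the last corollary, thresholds over $\mathbf F_q$ are computed after extension to its algebraic closure.

\begin{corollary}\label{acc}
Suppose that $n\leq4$.

(i) For every non-zero proper ideal $\fa\subset R$ there is $N$ such that $\fb+\fm^N=\fa+\fm^N$ implies $\lct(\fb)\geq\lct(\fa)$.

(ii) For every finite field $\mathbf F_q$, the thresholds of the proper ideals of $\mathbf F_q[[x_1,\dots,x_n]]$ satisfy the ascending chain condition.
\end{corollary}

\textit{Proof:} (i) Take $c$, $\sigma$ and a sequence $v_i$ as in Proposition \ref{four}. Choose $N$ with $v_i(\fa)\leq(N-1)v_i(\fm)$ for all $i$. For $\fn=\fm^N$ we have $d_i\geq v_i(\fm)$, so Proposition \ref{criterion} applies. As $\sigma\geq0$, it gives $\lct(\fb)\geq c$.

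(ii) Suppose that $c_i=\lct(\fa_i)$ is strictly increasing. The rings $\mathbf F_q[[x]]/\fm^N$ are finite. Passing to a subsequence, we may assume that $\fa_i+\fm^N$ is independent of $i\geq N$, for each $N$. The intersection $\fa$ of these ideals satisfies $\fa+\fm^N=\fa_i+\fm^N$ for $i\geq N$. By (\ref{approx}),
$$\lct(\fa)=\inf_N\lct(\fa+\fm^N)\geq\sup_ic_i>0.$$
By (i), $c_i\geq\lct(\fa)$ for large $i$. This is a contradiction. \hfill$\Box$

\begin{remark}
\textbf{a)} The use of the extra factor $\fm^\sigma$ comes from \cite{dFEM}. The compactness argument over a finite field is the one used for $F$-pure thresholds in \cite{HNW}.

\textbf{b)} The bound $n\leq4$ enters only through Proposition \ref{four}. The same proof gives Corollary \ref{acc} in dimension $n$ as soon as log resolutions exist for $F$-finite schemes of dimension at most $n-1$.
\end{remark}

\end{document}
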